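\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{chunk}[theorem]{}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\V}{\mathrm{V}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
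\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\wh}{\widehat}

\title{Big Cohen--Macaulay test ideals are coherent on an excellent scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Test ideal, big Cohen--Macaulay algebra, perfectoid ring, localization, openness of loci.}

\begin{document}

\begin{abstract}
In mixed characteristic, test ideals are defined one complete local ring at a time, using perfectoid big Cohen--Macaulay algebras. A basic problem is whether the ideals attached to the points of a scheme come from a single coherent sheaf. This is known for schemes of finite type over a discrete valuation ring, by way of the $p$-adic Riemann--Hilbert correspondence. We prove it, at all points of residue characteristic $p$, for every normal excellent scheme with a dualizing complex. It follows that these test ideals commute with localization at primes containing $p$, and that the BCM-regular and BCM-rational loci are open in the special fiber.
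\end{abstract}
\maketitle

Fix a prime number $p$. Let $(R,\m)$ be a complete normal local domain of mixed characteristic $(0,p)$, with canonical module $\omega_R$ and absolute integral closure $R^+$. To a perfectoid big Cohen--Macaulay $R^+$-algebra $B$, Ma and Schwede \cite{MS} attach the module
\[
\tau_B(\omega_R)=\im\big(\Hom_R(B,\omega_R)\xrightarrow{\ \varphi\,\mapsto\,\varphi(1)\ }\omega_R\big),
\]
which is Matlis dual to the image of $H^{\dim R}_\m(R)$ in $H^{\dim R}_\m(B)$. All sufficiently large $B$ give the same submodule, the \emph{BCM test module} $\tau(\omega_R)$. A variant gives the \emph{BCM test ideal} $\tau(R,\Delta)\subseteq R$ of a pair; see \S\ref{application}. These play the roles of multiplier ideals in characteristic zero and of test ideals in characteristic $p$.

The definition uses Matlis duality and enormous algebras, and it does not visibly relate the objects attached to different points of a scheme. Their compatibility with localization was raised as a question in \cite{MS}. Our main result is that they glue.

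\begin{introthm}\label{thmA}
Let $X$ be a normal integral excellent Noetherian scheme with a dualizing complex, on which $p\neq 0$. Let $\fX$ be its formal completion along $X_p=\V(p)$. There is a unique coherent subsheaf $\tau(\omega_\fX)\subseteq\omega_\fX$ such that
\[
\tau(\omega_\fX)_x\cdot\wh{\cO}_{X,x}=\tau\big(\omega_{\wh{\cO}_{X,x}}\big)\qquad\text{for every }x\in X_p .
\]
If $X$ is proper over a $p$-adically complete Noetherian ring, then $\tau(\omega_\fX)$ is the completion of a coherent subsheaf of $\omega_X$.
\end{introthm}

The strongest earlier result known to us is that of Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek \cite{BMP}, who construct such a sheaf when $X$ is of finite type over a discrete valuation ring. They rely on the $p$-adic Riemann--Hilbert functor, which we do not use. Theorem~\ref{thmA} needs no base ring and puts no condition on residue fields. In particular, it covers projective schemes over arbitrary complete local rings, the setting of the global test ideals of Hacon, Lamarche and Schwede \cite{HLS}. The simplest case is that of the spectrum of a complete local ring.

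\begin{introcor}\label{corB}
Let $R$ be a complete normal local domain of mixed characteristic $(0,p)$, and let $Q$ be a prime containing $p$. Then $\tau(\omega_R)\cdot\wh{R_Q}=\tau(\omega_{\wh{R_Q}})$.
\end{introcor}

Two limits of these statements should be noted. They concern points of residue characteristic $p$ only: \cite{BMP} also identifies the sheaf on the generic fiber with a multiplier module, and we do not extend that part of their work. They also concern sufficiently large $B$, and say nothing about the particular choice $B=\wh{R^+}$.

Call $R$ \emph{BCM-rational} if it is Cohen--Macaulay and $\tau(\omega_R)=\omega_R$, and call $(R,\Delta)$ \emph{BCM-regular} if $\tau(R,\Delta)=R$. Both terms refer here to perfectoid algebras, and at a point of a scheme they refer to the completed local ring. The next result is the mixed characteristic counterpart of the openness of the F-rational and strongly F-regular loci \cite{Velez,HY,LM}.

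\begin{introcor}\label{corC}
Let $X$ be as in Theorem~\ref{thmA}, and let $\Delta\geq0$ be a $\mathbb Q$-divisor with $K_X+\Delta$ $\mathbb Q$-Cartier. The ideals $\tau(\wh\cO_{X,x},\Delta)$, for $x\in X_p$, are the completed stalks of a coherent ideal of $\cO_\fX$. The BCM-regular locus of $(X,\Delta)$ is open in $X_p$. So is the BCM-rational locus of $X$, whether or not such a $\Delta$ exists.
\end{introcor}

Our strategy comes from the work of De Stefani, Jeffries, KC and N\'u\~nez-Betancourt on Betti tables of tangent cones \cite{DJKN}, which builds on Hironaka \cite{Hironaka} and Bennett \cite{Bennett}. They show that at a general point $\q$ of $\V(\p)$ the singularity splits into the singularity at $\p$ and some regular directions along $\V(\p)$ that do not affect the invariant. Noetherian induction then gives a global statement. We do the same for $\tau$. The algebra $B$ is too large for generic freeness, so we remove the regular directions inside the big Cohen--Macaulay algebras at the points $\q$, and multiply the resulting algebras together to get one at $\p$.

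\section{Preliminaries.}

A regular sequence is required to have nonzero quotient. For a sequence $x=x_1,\dots,x_h$ we write $x^k=x_1^k,\dots,x_h^k$. The completion of a local ring $R$ is $\wh R$.

\subsection{Perfectoid rings.}

Perfectoid rings are meant in the sense of \cite{BS}. Call a ring \emph{preperfectoid} if its $p$-adic completion is perfectoid. For the first two facts below see \cite[\S2.1]{CS}. The third is the almost purity theorem, \cite[Theorem~10.9]{BS}, together with \cite[Theorem~7.4 and Corollary~8.14]{BS}.

\begin{enumerate}[(P1)]
\item Perfectoid rings are reduced, and they are stable under products and $p$-completed tensor products. An absolutely integrally closed domain is preperfectoid.
\item Let $C$ be preperfectoid. Then so is every localization of $C$, and so is $C/(t^{1/p^\infty})$ for any finite sequence $t$ with compatible $p$-power roots in $C$. The completion of $C$ along a finitely generated ideal containing a power of $p$ is perfectoid.
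\item Let $P$ be perfectoid and $g\in P$. The universal perfectoid $P/(g)$-algebra is a quotient $P/\fg$. Let $P'$ be a finite, finitely presented $P$-algebra with an action of a finite group $\Gamma$, such that $P'[1/g]$ is a $\Gamma$-Galois cover of $P[1/g]$. Then there is a universal perfectoid $P'$-algebra $S$, and for each $N$ the ideal $\fg$ kills the kernel and cokernel of
\[
(S\otimes_PS)/p^N\longrightarrow\prod_{\gamma\in\Gamma}S/p^N,\qquad s\otimes s'\longmapsto(\gamma(s)s')_\gamma .
\]
\end{enumerate}

\subsection{Test algebras.}

In this subsection $(R,\m)$ is an excellent normal local domain of mixed characteristic $(0,p)$, so that $\wh R$ is a normal domain. A \emph{test algebra} for $R$ is an $\m$-adically complete perfectoid $\wh R^{+}$-algebra on which a system of parameters of $R$ is a regular sequence. We use the following results.

\begin{enumerate}[(B1)]
\item If one system of parameters of a Noetherian local ring is regular on a module, then every system of parameters is regular on the completion of that module \cite[Corollary~8.5.3]{BH}. Over a regular local ring such a completion is faithfully flat \cite[6.7]{HH}.
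\item Test algebras exist \cite{Andre}. Any set of test algebras for $R$ maps, by $\wh R^{+}$-algebra homomorphisms, to a single test algebra \cite[Theorem~4.9]{MS}.
\end{enumerate}

Completing a big Cohen--Macaulay algebra does not change its top local cohomology, so test algebras suffice for computing $\tau$. By (B1), every system of parameters of every finite extension of $\wh R$ inside $\wh R^+$ is regular on a test algebra.

The next two lemmas use approximation in the manner of Smith \cite{Smith} and Lyu \cite{Lyu}.

\begin{lemma}\label{points}
Let $R^\sharp$ be the localization of $R^+$ at a maximal ideal. A finitely presented $R$-algebra $T$ that maps to $\wh R^{+}$ also maps to $R^\sharp$.
\end{lemma}

\begin{proof}
The image of $T$ lies in a finite extension $S$ of $\wh R$. By Popescu's theorem \cite[Tag~07GC]{Stacks}, $\wh R$ is a filtered colimit of smooth $R$-algebras $T_\lambda$. For large $\lambda$, the algebra $S$ descends to a finite $T_\lambda$-algebra $S_\lambda$, the map $T\to S$ factors through $S_\lambda$, and $\Spec S_\lambda\to\Spec T_\lambda$ is surjective \cite[IV, 8.10.5]{EGA}.

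The ring $R^\sharp$ is Henselian, so the point $T_\lambda\to\wh R\to R/\m$ lifts to a map $T_\lambda\to R^\sharp$. The finite $R^\sharp$-algebra $S_\lambda\otimes_{T_\lambda}R^\sharp$ has a prime lying over $0$. The quotient by that prime is $R^\sharp$, because $R^\sharp$ is absolutely integrally closed.
\end{proof}

\begin{lemma}\label{recipe}
Let $C$ be a preperfectoid $R^+$-algebra on which a system of parameters $x$ of $R$ is regular. Then there is an $R$-algebra map from $C$ to a test algebra for $R$.
\end{lemma}

\begin{proof}
Localize $C$ at a maximal ideal of $R^+$ in the support of $C/(x)C$, and complete $\m$-adically. By (P2) and (B1) the result is a perfectoid $R^\sharp$-algebra $C_1$ on which $x$ is regular.

Write $\wh R^+$ as a directed colimit of finitely presented $R$-algebras $T_\lambda$, and use Lemma~\ref{points} to choose $R$-algebra maps $\varphi_\lambda\colon T_\lambda\to C_1$. Set $C_2=\varinjlim_\lambda\prod_{\mu\geq\lambda}C_1$. Sending $t\in T_\lambda$ to $(\varphi_\mu(t))_{\mu\geq\lambda}$ makes $C_2$ an $\wh R^+$-algebra. The ring $C_2$ is a localization of a power of $C_1$, so it is preperfectoid, and $x$ is regular on it. Its $\m$-adic completion is a test algebra.
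\end{proof}

The following construction is due to Gabber \cite{Gabber}.

\begin{lemma}\label{gabber}
Suppose $R$ is complete. Let $D$ be a test algebra, $J\subseteq R$ an ideal, and $z,g\in R$ with $g\neq0$. If $g^{1/p^e}z\in JD$ for all $e$, then $z\in JB$ for some test algebra $B$.
\end{lemma}

\begin{proof}
Let $u=(g^{1/p^e})_e\in\prod_eD$ and $C=(\prod_eD)[1/u]$. Then $C$ is preperfectoid and $z\in JC$. By Lemma~\ref{recipe} it is enough to show that $\m C\neq C$. Otherwise there is an $N$ with $g^{N/p^e}\in\m D$ for all $e$, so $g^N\in\bigcap_e\m^{p^e}D=0$. This is impossible, since $g$ is a nonzerodivisor on $D$.
\end{proof}

\subsection{Gorenstein presentations.}

A \emph{presentation} is a Gorenstein ring $G$ with a chosen minimal prime $I$, such that $R=G/I$ is an excellent normal domain in which $p\neq0$. We set
\[
\omega=(0:_GI)=\Hom_G(R,G),\qquad Z(G)=\V(I+(p))\subseteq\Spec G .
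\]
Then $\omega$ is a canonical module of $R$, and $\dim G_\q=\dim R_\q$ for all $\q\supseteq I$. A presentation is \emph{local} if $G$ is local and $p$ is not a unit. A \emph{map} of presentations is a flat homomorphism $G\to H$ for which $IH$ is the chosen prime of $H$.

\begin{example}\label{ex}
Let $R$ be an excellent normal domain with a dualizing complex and with $p\ne0$. By Kawasaki's theorem \cite[Corollary~1.4]{Kawasaki}, $R=G_0/I_0$ for a Gorenstein ring $G_0$. Dividing $G_0$ by a maximal regular sequence in $I_0$ gives a presentation of $R$. Polynomial extensions of a presentation are again presentations, as are localizations at points of $Z(G)$ and their completions.
\end{example}

Let $G$ be a local presentation. A test algebra for $G$ means a test algebra $B$ for $R$. Since $\Hom_{\wh G}(B,\wh G)=\Hom_{\wh R}(B,\omega\wh G)$, we may regard $\tau_B(\omega_{\wh R})$ as the ideal
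\[
\tau_B=\{\varphi(1)\mid\varphi\in\Hom_{\wh G}(B,\wh G)\}\subseteq\omega\wh G .
\]
We write $\tau(G)=\bigcap_B\tau_B$ for the BCM test module. A map $B\to B'$ gives $\tau_{B'}\subseteq\tau_B$, so by (B2) we have $\tau(G)=\tau_B$ for some $B$.

\begin{lemma}\label{colon}
Let $G$ be a complete local presentation, $B$ a test algebra, and $x$ part of a system of parameters of $G$.
\begin{enumerate}[\rm(1)]
\item An element $z\in G$ lies in $(x)B$ if and only if $z\tau_B\subseteq(x)$.
\item If $Q$ is a prime containing $I+(x)$, then $(x)B_Q\neq B_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose first that $x$ is a full system of parameters. The injective hull of the residue field is $E=\varinjlim G/(x^k)$, and $E\otimes B=\varinjlim B/(x^k)B$. Both systems have injective transition maps. The Matlis dual of $E\to E\otimes B$ is the evaluation map $\Hom_G(B,G)\to G$, so the kernel of $E\to E\otimes B$ is $(0:_E\tau_B)$. This proves the claim in this case.

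In general, extend $x$ to a system of parameters $x,t$. We have $B=\varprojlim B/(t^k)B$, and $x$ is regular on each term. Passing to the limit of the Koszul complexes on $x$ gives $B/(x)B=\varprojlim B/(x,t^k)B$. So $(x)B=\bigcap_k(x,t^k)B$, and the same holds in $G$. Now apply the first case.

(2) Since $E\otimes B\neq0$, there is a nonzero map $B\to G$. Composing it with multiplication by an element of $B$ shows that $\tau_B\neq0$. As $\omega$ is torsion-free over $R$, we get $\tau_BG_Q\neq0$. If some $w\notin Q$ were in $(x)B$, then $w^k\tau_B\subseteq(x)^k$ for all $k$, and so $\tau_BG_Q\subseteq\bigcap_kQ^kG_Q=0$.
\end{proof}

Thus, for a local presentation $G$, part of a system of parameters $x$, and $z\in\wh G$,
\begin{equation}\label{dict}
z\,\tau(G)\subseteq(x)\wh G\quad\Longleftrightarrow\quad z\in(x)B\ \text{ for some test algebra }B .
\end{equation}
Part (1) of the lemma is a form of the trace property of complete modules studied in \cite{DET}.

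\section{Main results}

Fix a presentation $G$ and an integer $n\geq1$. For $\q\in Z(G)$ put
\[
\tau_n(\q)=\tau(G_\q)+p^n\omega\wh{G_\q}.
\]
We say that a submodule $\ft$ with $p^n\omega\subseteq\ft\subseteq\omega$ is \emph{correct at} $\q$ if $\ft\wh{G_\q}=\tau_n(\q)$. Theorem~\ref{thmA} will follow from the next statement by induction.

\begin{theorem}\label{generic}
If $\ft$ is correct at $\p\in Z(G)$, then there is an $f\in G\smallsetminus\p$ such that $\ft$ is correct at every $\q\in\V(\p)\smallsetminus\V(f)$.
\end{theorem}

The proof has two parts. One compares a point with its generizations, and the other compares $\p$ with a dense set of its specializations.

\begin{chunk}
The first part rests on the fact that a discriminant detects membership in $JB$. Results of this type are proved in \cite[\S5]{CLMST} and \cite[Theorem~8.11]{BMP}, and we claim no novelty for the next proposition. We include a proof because we need arbitrary residue fields and residue field extensions.
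\end{chunk}

\begin{proposition}\label{disc}
Let $A$ be a complete unramified regular local ring of mixed characteristic, $R$ a normal domain finite over $A$ and containing it, and $0\ne g\in A$ an element such that $R[1/g]$ is \'etale over $A[1/g]$. Let $J\subseteq R$ be primary to the maximal ideal, and let $z\in R$. If $z\in JB$ for some test algebra $B$, then $g^{1/p^e}z\in JR^+$ for all $e$.
\end{proposition}

\begin{proof}
Let $R'\subseteq R^+=A^+$ be the normalization of $A$ in a Galois closure of the fraction field of $R$, with group $\Gamma$. Then $R'[1/g]$ is a $\Gamma$-Galois cover of $A[1/g]$. For $\gamma\in\Gamma$, extend $\gamma^{-1}$ to an automorphism of $A^+$ and compose it with $A^+\to B$. This gives a test algebra in which $\gamma(z)$ lies in the extension of $\gamma(J)$. By (B2) there is one test algebra $C$ with
\[
\gamma(z)\in\gamma(J)C\qquad\text{for all }\gamma\in\Gamma .
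\]

Write $A=V[\![T_1,\dots,T_s]\!]$ with $V$ a Cohen ring with residue field $k$, and let $\Lambda\subseteq V$ lift a $p$-basis of $k$. Adjoining compatible $p^e$-th roots of $p$, of the $T_i$, and of finitely many elements of $\Lambda$ gives a directed family of regular local rings $A_\alpha\subseteq A^+$, finite over $A$. Let $P$ be the $\m_A$-adic completion of their union. It is the completion of $W(k^{\mathrm{perf}})[p^{1/p^\infty},T^{1/p^\infty}]$, so it is perfectoid. It maps to $C$, and also to the $\m_A$-adic completion $D$ of $A^+$, which is perfectoid by (P1) and (P2).

Choose $N$ with $\m_A^N\subseteq J$. By (B1), $C$ is faithfully flat over each $A_\alpha$. Hence $C/\m_A^NC$ is faithfully flat over $P/\m_A^NP=\varinjlim A_\alpha/\m_A^NA_\alpha$.

Apply (P3) to $P'=R'\otimes_AP$. The ring $S$ maps to both $C$ and $D$. If $\fg$ kills the kernel and cokernel of a linear map $\phi$, then for $u,v\in\fg$ there is a linear map $\psi$ with $\psi\phi=uv$. So $\fg^2$ kills the kernel of every base change of $\phi$. In particular, it kills the kernel of
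\[
(S/JS)\otimes_PC\longrightarrow\prod_{\gamma\in\Gamma}C/\gamma(J)C .
\]
The element $z\otimes1$ is in this kernel. Faithful flatness gives $\fg^2z\subseteq JS$, and therefore $\fg^2z\subseteq JD$.

The $p$-adic completion of $D/\fg D$ is perfectoid, hence reduced, and $g$ vanishes in it. So $g^{1/p^{e+1}}\in\fg D+p^ND$, and it follows that $g^{1/p^e}z\in JD$. Finally, $D/JD=R^+/JR^+$.
\end{proof}

Every complete normal local domain of mixed characteristic admits such a pair $(A,g)$, by the Cohen structure theorem and because its fraction field has characteristic zero.

\begin{corollary}\label{persist}
If $G\to H$ is a local map of local presentations, then $\tau(H)\subseteq\tau(G)\wh H$.
\end{corollary}

\begin{proof}
Let $R$ and $R'$ be the rings presented by $G$ and $H$. The injection $\wh R\to\wh{R'}$ extends to absolute integral closures. Let $x$ be a system of parameters of $G$, and set $\fc=((x):_{\wh G}\tau(G))$.

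Let $z\in\fc$. By \eqref{dict} and Proposition~\ref{disc}, there is a nonzero $g\in\wh R$ with $g^{1/p^e}z\in(x)\wh R^+$ for all $e$. These relations hold in any test algebra for $H$. Lemma~\ref{gabber} and \eqref{dict} then give $z\tau(H)\subseteq(x)\wh H$. By flatness, and duality in the Artinian Gorenstein ring $G/(x)$,
\[
\tau(H)\subseteq\big((x):_{\wh G}\fc\big)\wh H=(\tau(G)+(x))\wh H .
\]
Replace $x$ by $x^k$ and apply the Krull intersection theorem.
\end{proof}

\begin{proposition}\label{localize}
If $G$ is a complete local presentation and $Q\in Z(G)$, then $\tau(G)\wh{G_Q}=\tau(G_Q)$.
\end{proposition}

\begin{proof}
Let $x\subseteq Q$ be a regular sequence in $G$ of length $\operatorname{height}Q$. We claim that for $z\in G$,
\[
z\tau(G)\subseteq(x)G_Q\quad\Longleftrightarrow\quad z\tau(G_Q)\subseteq(x)\wh{G_Q}.
\]
Given the claim, the two ideals in the statement have the same annihilator in the Artinian Gorenstein ring $G_Q/(x)$, so they agree modulo $(x)$. Replacing $x$ by its powers finishes the proof.

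Assume the left side. Then $wz\tau(G)\subseteq(x)$ for some $w\notin Q$, so $wz\in(x)B$ for a test algebra $B$. By Lemma~\ref{colon}(2), $x$ is regular on the preperfectoid $(R_Q)^+$-algebra $B_Q$. Lemma~\ref{recipe} maps $B_Q$ to a test algebra for $G_Q$, and \eqref{dict} gives the right side.

Assume the right side. Choose $A\subseteq R$ and $g\in A$ as in Proposition~\ref{disc}. The completion of $A_{Q\cap A}$ is an unramified regular local ring, and $\wh{R_Q}$ is finite over it and \'etale away from $g$. So that proposition gives $g^{1/p^e}z\in(x)\wh{R_Q}^{\,+}$ for all $e$. Apply Lemma~\ref{points} to the $R_Q$-algebra
\[
R_Q[Y,s_1,\dots,s_h]\big/\big(Y^{p^e}-g,\ Yz-\textstyle\sum_ix_is_i\big)
\]
and to each maximal ideal of $(R_Q)^+$. Two $p^e$-th roots of $g$ differ by a unit, so we obtain
\[
g^{1/p^e}z\in(x)(R^+)_Q\qquad\text{for all }e .
\]

Choose $w\in R\smallsetminus Q$ lying in $(x)R_{Q'}$ for every minimal prime $Q'\neq Q$ of $(x)R$. Let $D$ be a test algebra for $R$. The annihilator in $R$ of the class of $wg^{1/p^e}z$ in $D/(x)D$ is contained in no minimal prime of $(x)R$. So it contains a unit, or an element $t$ such that $x,t$ is part of a system of parameters. In either case the class is zero. By Lemma~\ref{gabber} and \eqref{dict}, $wz\tau(G)\subseteq(x)$, which gives the left side.
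\end{proof}

\begin{chunk}
For the second part, we show that a relation holding at a dense set of points of $\V(\p)$, modulo parameters along $\V(\p)$, also holds at $\p$. The next lemma is the step that takes the place of generic freeness.
\end{chunk}

\begin{lemma}\label{limit}
Let $G$ be a presentation, $\p\in Z(G)$, and $z\in G$. Let $w$ be a sequence in $G$ that is a system of parameters of $G_\p$. Suppose that $G\to H_i$ is a family of maps to local presentations such that
\begin{enumerate}[\rm(i)]
\item each element of $G\smallsetminus\p$ is a unit in some $H_i$, and
\item each $H_i$ has a system of parameters $w,t_i$ with $z\tau(H_i)\subseteq(w,t_i)\wh{H_i}$.
\end{enumerate}
Then $z\tau(G_\p)\subseteq(w)\wh{G_\p}$.
\end{lemma}

\begin{proof}
Let $R_i$ be the ring presented by $H_i$, and extend the injection $R\to\wh{R_i}$ to $R^+\to\wh{R_i}^+$. By \eqref{dict} there is a test algebra $B_i$ for $H_i$ with $z\in(w,t_i)B_i$. Choose compatible $p$-power roots of the elements of $t_i$ in $\wh{R_i}^+$. For each $e$, the sequence $t_i^{1/p^e},w$ is a system of parameters of a finite extension of $\wh{R_i}$, so it is regular on $B_i$. Hence $w$ is regular on
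\[
B_i/(t_i^{1/p^\infty})=\varinjlim_eB_i/(t_i^{1/p^e}).
\]
Let $C_i$ be the completion of this ring at the maximal ideal of $H_i$. It is perfectoid by (P2). By (B1), applied over $H_i/(t_i)$, the sequence $w$ is regular on $C_i$. Moreover $z\in(w)C_i$.

The product $C=\prod_iC_i$ is a perfectoid $R^+$-algebra on which $w$ is regular, and $z\in(w)C$. By (i), no element of $G\smallsetminus\p$ lies in $(w)C$. So $w$ is regular on the preperfectoid $(R_\p)^+$-algebra $C_\p$. Now apply Lemma~\ref{recipe} and \eqref{dict}.
\end{proof}

Lemma~\ref{limit} handles one fixed element $z$. We will need linear combinations whose coefficients change from point to point. For $c=(c_1,\dots,c_r)$ we write $z(c)=\sum_jc_jz_j$.

\begin{setup}\label{setup}
Let $G$ be a presentation and $\p\in Z(G)$. Fix a sequence $x$ and elements $\sigma,z_1,\dots,z_r$ of $G$ such that
\begin{enumerate}[(1)]
\item $x$ is a system of parameters of $G_\p$, $\p\sigma\subseteq(x)$, and $\sigma\notin(x)G_\p$;
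\item $z_j\tau(G_\p)\subseteq(x,\sigma)\wh{G_\p}$ for all $j$;
\item $z(c)\tau(G_\p)\not\subseteq(x)\wh{G_\p}$ whenever $c\in G_\p^r$ has a unit coordinate.
\end{enumerate}
\end{setup}

We first treat generic coefficients. Let $a=a_1,\dots,a_r$ be indeterminates.

\begin{lemma}\label{poly}
In Setup~\ref{setup}, let $\fP$ be a prime of $G[a]$ that lies over $\p$ and does not contain all the $a_j$. Put $H=G[a]_\fP$, and let $y$ lift a regular system of parameters of $H/\p H$. Then $z(a)\tau(H)\not\subseteq(x,y)\wh H$.
\end{lemma}

\begin{proof}
We may assume $G=G_\p$. Set $k=\kappa(\p)$ and $k'=\kappa(\fP)$. For any local map $G\to H'$ of local presentations, flatness shows that multiplication by $\sigma$ identifies $\wh{H'}/\p\wh{H'}$ with $(x,\sigma)\wh{H'}/(x)\wh{H'}$. By (2), we can therefore define linear maps
\[
\lambda_j\colon\tau(G)\wh{H'}\longrightarrow\wh{H'}/\p\wh{H'},\qquad z_j\eta\equiv\lambda_j(\eta)\,\sigma\pmod{(x)} .
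\]
They are compatible with maps of $H'$, and their domain contains $\tau(H')$ by Corollary~\ref{persist}.

Suppose that $z(a)\tau(H)\subseteq(x,y)\wh H$. Since $\wh H/(y)$ is flat over $G$, multiplication by $\sigma$ embeds $k'=\wh H/(\p,y)$ into $\wh H/(x,y)$. So $\sum_ja_j\lambda_j(\eta)$ vanishes in $k'$ for every $\eta\in\tau(H)$.

Make an invertible $G$-linear change of the $a_j$, and the dual change of the $z_j$. This preserves $z(a)$ and Setup~\ref{setup}. We may thus assume that $a_1,\dots,a_m$ are $k$-linearly independent in $k'$ and that $a_j\in\fP$ for $j>m$, where $m\geq1$.

Take $m$ copies $a^{(1)},\dots,a^{(m)}$ of the variables, with corresponding copies $\fP^{(i)}$ of $\fP$, and set
\[
\delta=\det\big(a^{(i)}_j\big)_{1\leq i,j\leq m}.
\]
By linear independence, $\delta$ is nonzero in the $m$-fold tensor product $k'\otimes_k\dots\otimes_kk'$. Choose a prime of this ring at which $\delta$ has nonzero germ. Let $(H',\n')$ be the corresponding localization of $G[a^{(1)},\dots,a^{(m)}]$. Then $H'$ is flat and local over each of the $m$ copies of $H$, and
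\[
\delta\notin\mathfrak J:=\textstyle\sum_i\fP^{(i)}H' .
\]

Let $\eta\in\tau(H')$. Corollary~\ref{persist}, applied to the $i$-th copy of $H$, shows that $\sum_{j\leq m}a_j^{(i)}\lambda_j(\eta)$ vanishes in $\wh{H'}/\mathfrak J\wh{H'}$. By Cramer's rule so does $\delta\lambda_1(\eta)$. Hence $\lambda_1(\eta)$ is not a unit.

Let $u$ lift a regular system of parameters of the regular ring $H'/\p H'$. We have shown that
\[
z_1\tau(H')\subseteq(x)\wh{H'}+\sigma\n'\wh{H'}\subseteq(x,u)\wh{H'} .
\]
Lemma~\ref{limit}, for the single map $G\to H'$, gives $z_1\tau(G)\subseteq(x)\wh G$. This contradicts (3).
\end{proof}

In Setup~\ref{setup}, let $G\to H$ be a map to a local presentation $(H,\n)$. Call $H$ \emph{deficient} if $z_j\tau(H)\subseteq(x,\sigma)\wh H$ for all $j$, and
\[
z(c)\,\tau(H)\subseteq(x)\wh H+\sigma\n\wh H
\]
for some $c\in H^r$ with a unit coordinate.

\begin{proposition}\label{deficient}
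In Setup~\ref{setup}, the following hold.
\begin{enumerate}[\rm(a)]
\item If $\n$ lies over $\p$ and $H/\p H$ is geometrically regular over $\kappa(\p)$, then $H$ is not deficient.
\item The primes $\q\in\V(\p)$ for which $G_\q$ is deficient are not dense in $\V(\p)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Given a deficient $(H,\n)$ with vector $c$, let $(H^*,\n^*)$ be the localization of $H[a]$ at $(\n,a-c)$. We have $z(a)=z(c)+\sum_j(a_j-c_j)z_j$. So Corollary~\ref{persist} gives $z(a)\tau(H^*)\subseteq(x)\wh{H^*}+\sigma\n^*\wh{H^*}$. Since $\p\sigma\subseteq(x)$, it follows that
\begin{equation}\label{star}
z(a)\,\tau(H^*)\subseteq(x,v)\wh{H^*}\qquad\text{for every sequence $v$ with }\n^*=\p H^*+(v).
\end{equation}
Note that $\n^*$ does not contain all the $a_j$.

(a) Suppose $H$ is deficient. Let $\fP=\n^*\cap G[a]$, which lies over $\p$, and choose $y\subseteq G[a]$ as in Lemma~\ref{poly}. The map $G[a]_\fP\to H^*$ is flat and local. Its closed fiber is a localization of $(H/\p H)\otimes_{\kappa(\p)}\kappa(\fP)$, so it is regular. Let $t$ lift a regular system of parameters of this fiber. Then $x,y,t$ is a system of parameters of $H^*$, and $\n^*=\p H^*+(y,t)$. By \eqref{star} and Lemma~\ref{limit}, $z(a)\tau(G[a]_\fP)$ is contained in the ideal generated by $x,y$. This contradicts Lemma~\ref{poly}.

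(b) Suppose that the deficient primes $\q_i$ are dense in $\V(\p)$. For each of them, $(G_{\q_i})^*=G[a]_{\fQ_i}$ for a prime $\fQ_i$ over $\q_i$. The closure of $\{\fQ_i\}$ has finitely many irreducible components, and one of them, say $\V(\fP)$, dominates $\V(\p)$. The $\fQ_i$ that contain $\fP$ are dense in $\V(\fP)$. In particular, $\fP$ lies over $\p$ and does not contain all the $a_j$. Choose $y\subseteq G[a]$ as in Lemma~\ref{poly}.

The domain $G[a]/\fP$ is of finite type over $R$, so its regular locus is open. Hence there is an $F\notin\fP$ such that, after inverting $F$, the ring $G[a]/\fP$ is regular and $\fP=\p G[a]+(y)=\sqrt{(x,y)}$. Keep only the $\fQ_i$ in $\V(\fP)\smallsetminus\V(F)$. They are still dense, so each element outside $\fP$ lies outside one of them.

For each such $i$, let $t_i$ lift a regular system of parameters of $(G[a]/\fP)_{\fQ_i}$. Then $\p$ and $y,t_i$ generate the maximal ideal of $G[a]_{\fQ_i}$. Since this ring is Cohen--Macaulay, $x,y,t_i$ is a system of parameters of it. By \eqref{star}, Lemma~\ref{limit} applies to $G[a]$, $\fP$, the sequence $x,y$, and the element $z(a)$. Its conclusion again contradicts Lemma~\ref{poly}.
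\end{proof}

Instances of Setup~\ref{setup} come from the following piece of linear algebra.

\begin{lemma}\label{dual}
Let $(G,\p)$ be a Gorenstein local ring with ideals $\fs\subseteq\ft$. Let $x$ be a system of parameters with $(x)\cap\ft\subseteq\p\ft$, and let $\sigma$ lift a socle generator of $G/(x)$. Then there are $\eta_1,\dots,\eta_r\in\ft$ and $z_1,\dots,z_r\in G$ with
\begin{equation}\label{frame}
\ft=(\eta_1,\dots,\eta_r)+\fs,\qquad z_i\eta_j\equiv\delta_{ij}\sigma\pmod{(x)},\qquad z_i\fs\subseteq(x).
\end{equation}
Moreover, suppose that ideals and elements of an arbitrary Noetherian local ring $(H,\n)$ satisfy \eqref{frame}, and let $\tau\subseteq\ft$ be an ideal. Then $z_j\tau\subseteq(x,\sigma)$ for all $j$, and:
\begin{enumerate}[\rm(1)]
\item if $\tau+\fs=\ft$ and $\sigma\notin(x)$, then $z(c)\tau\not\subseteq(x)$ for every $c$ with a unit coordinate;
\item if $\tau+\fs\neq\ft$, then $z(c)\tau\subseteq(x)+\sigma\n$ for some $c$ with a unit coordinate. Only the class of $c$ modulo $\n$ matters.
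\end{enumerate}
\end{lemma}

Any system of parameters in a high power of $\p$ satisfies the hypothesis, by the Artin--Rees lemma.

\begin{proof}
Let the $\eta_j$ lift a basis of $\ft/(\p\ft+\fs)$. The dual basis gives linear maps from $\ft$ to the socle of $G/(x)$. They vanish on $(x)\cap\ft$. Since $G/(x)$ is self-injective, they are given by multiplication by elements $z_i$. This proves \eqref{frame}.

The containment $z_j\tau\subseteq(x,\sigma)$ is immediate from \eqref{frame}. For (1), note that $z(c)\fs\subseteq(x)$, while $z(c)\eta_j\equiv c_j\sigma$. For (2), choose a nonzero linear map $\ell\colon\ft\to H/\n$ that kills $\tau+\fs$, and let $c_j$ lift $\ell(\eta_j)$. If $\eta=\sum_jb_j\eta_j+s$ lies in $\tau$, with $s\in\fs$, then $z(c)\eta\equiv(\sum_jb_jc_j)\sigma$, and $\sum_jb_jc_j\in\n$ because $\ell(\eta)=0$.
\end{proof}

\begin{corollary}\label{basechange}
If $G\to H$ is a local map of local presentations with geometrically regular closed fiber, then $\tau(H)=\tau(G)\wh H$.
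\end{corollary}

\begin{proof}
Apply Lemma~\ref{dual} to $\wh G$, with $\fs=0$ and $\ft=\tau(G)$. We can choose $x$ in $G$. We can also choose $\sigma$ and the $z_j$ in $G$, since they matter only modulo $(x)$. By part (1) of the lemma we are in Setup~\ref{setup}. Corollary~\ref{persist} gives $\tau(H)\subseteq\tau(G)\wh H$. If this containment were strict, then $H$ would be deficient by part (2), contrary to Proposition~\ref{deficient}(a).
\end{proof}

\begin{corollary}\label{compat}
Let $\q'\subseteq\q$ be primes in $Z(G)$, let $Q$ be a prime of $\wh{G_\q}$ over $\q'$, and put $H=(\wh{G_\q})_Q$. Then
\[
\tau_n(\q)\wh H=\tau_n(\q')\wh H .
\]
In particular, a submodule that is correct at $\q$ is correct at $\q'$.
\end{corollary}

\begin{proof}
Proposition~\ref{localize} gives $\tau(G_\q)\wh H=\tau(H)$. The closed fiber of $G_{\q'}\to H$ is a localization of a formal fiber of the excellent ring $R_\q$, so Corollary~\ref{basechange} gives $\tau(H)=\tau(G_{\q'})\wh H$. The last assertion holds because such a $Q$ exists and $\wh H$ is faithfully flat over $\wh{G_{\q'}}$.
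\end{proof}

\begin{proof}[Proof of Theorem~\ref{generic}]
We are free to invert finitely many elements outside $\p$. So we may assume that every associated prime of $\omega/\ft$ is contained in $\p$. These primes belong to $Z(G)$, and $\ft$ is correct at them by Corollary~\ref{compat}.

Let $\q\in\V(\p)$. We first show that
\begin{equation}\label{upper}
\tau_n(\q)\subseteq\ft\wh{G_\q}.
\end{equation}
By flatness, an associated prime $Q$ of $(\omega/\ft)\otimes\wh{G_\q}$ lies over an associated prime $\q'$ of $\omega/\ft$. By Corollary~\ref{compat}, the two sides of \eqref{upper} agree after localizing at $Q$. So the image of $\tau_n(\q)$ in $(\omega/\ft)\otimes\wh{G_\q}$ has no associated primes, and \eqref{upper} follows.

Now apply Lemma~\ref{dual} to $G_\p$, with the ideals $\fs=p^n\omega$ and $\ft$. After inverting one more element, all the data lie in $G$, the relations \eqref{frame} hold in $G$, and $\p\sigma\subseteq(x)$. Since $\ft$ is correct at $\p$, part (1) of the lemma puts us in Setup~\ref{setup}.

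If $\ft$ is not correct at some $\q\in\V(\p)$, then \eqref{upper} and part (2) of the lemma show that $G_\q$ is deficient. By Proposition~\ref{deficient}(b), all such $\q$ lie in a proper closed subset of $\V(\p)$. Hence they lie in $\V(f)$ for some $f\notin\p$.
\end{proof}

\begin{chunk}\label{open}
The set of points at which a given $\ft$ is correct is stable under generization, by Corollary~\ref{compat}. With each of its points $\p$, it contains a nonempty open subset of $\V(\p)$, by Theorem~\ref{generic}. By Noetherian induction, in the form of Nagata's criterion \cite[Theorem~24.2]{Matsumura}, this set is open in $Z(G)$. Also, two submodules that are correct at $\q$ have the same localization at $\q$, by faithful flatness.
\end{chunk}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Uniqueness is clear, since coherent subsheaves of $\omega_\fX$ are determined by their completed stalks. For existence we may therefore work locally. By Example~\ref{ex}, we may assume that $X=\Spec R$ has a presentation $G$ and that $\omega_X$ corresponds to $\omega$. Fix $n\geq 1$.

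We claim that for each $\p\in Z(G)$ some submodule is correct at $\p$. We argue by induction on the height of $\p$. By \ref{open}, the submodules already found at the primes $\q'\subsetneq\p$ glue to a coherent subsheaf of $\omega/p^n\omega$ on the punctured spectrum of $R_\p/p^nR_\p$. Extending this subsheaf gives a submodule $\ft'$ that is correct at all $\q'\subsetneq\p$ in $Z(G)$.

A nonmaximal prime $Q$ of $\wh{G_\p}$ lies over some $\q'\subsetneq\p$. The submodules $\ft'\wh{G_\p}$ and $\tau_n(\p)$ agree at $Q$. This follows from Corollary~\ref{compat} if $\q'\in Z(G)$, and otherwise both localize to $\omega$. So for some $N$ we have $\p^N\ft'\wh{G_\p}\subseteq\tau_n(\p)$, with a quotient of finite length. Finite length submodules of $(\omega/\p^N\ft')\otimes\wh{G_\p}$ are extended from $G_\p$. Hence $\tau_n(\p)$ is extended from a submodule of $\omega_\p$, and the preimage of that submodule in $\omega$ is correct at $\p$. This proves the claim.

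By \ref{open} again, these submodules glue to a submodule $\ft_n$ that is correct at every point of $Z(G)$. Uniqueness gives $\ft_{n+1}+p^n\omega=\ft_n$. So the modules $\omega/\ft_n$ define a coherent quotient of $\omega_\fX$, and we let $\tau(\omega_\fX)$ be its kernel. At each $\q\in Z(G)$, the completed stalk of this kernel agrees with $\tau(G_\q)$ modulo $p^n\omega\wh{G_\q}$ for every $n$. By the Krull intersection theorem the two are equal.

The last assertion of the theorem is Grothendieck's existence theorem \cite[III, 5.1.4]{EGA}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
By the Cohen structure theorem and the construction in Example~\ref{ex}, $R$ has a complete local presentation. Apply Proposition~\ref{localize}.
\end{proof}

\subsection{An application to pairs.}\label{application}

We recall the test ideal of a pair from \cite[\S6]{MS}. Let $R$ be a complete normal local domain of mixed characteristic, and let $\Delta\geq0$ be a $\mathbb Q$-divisor with $K_R+\Delta$ $\mathbb Q$-Cartier. Choose $K_R$ effective, so that $R\subseteq\omega_R=R(K_R)$, and write $N(K_R+\Delta)=\operatorname{div}(f)$. For all sufficiently large test algebras $B$,
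\[
\tau(R,\Delta)=\{\varphi(f^{1/N})\mid\varphi\in\Hom_R(B,\omega_R)\}.
\]
This submodule of $\omega_R$ is contained in $R$ and does not depend on the choices made.

\begin{proof}[Proof of Corollary~\ref{corC}]
As before, the problem is local. Assume that $X=\Spec R$, that $K_X$ is effective, and that $N(K_X+\Delta)=\operatorname{div}(f)$ with $f\in R$. Let $S$ be the normalization of $R[f^{1/N}]\subseteq R^+$. It is finite over $R$, so Theorem~\ref{thmA} applies to $Y=\Spec S$, with formal completion $\mathfrak Y$. We have $\omega_S=\Hom_R(S,\omega_R)$, and we let $\Tr\colon\omega_S\to\omega_R$ be evaluation at $1$.

Let $\q\in X_p$, and let $Q$ be a prime of $S$ over $\q$. The rings $\wh{R_\q}\subseteq\wh{S_Q}$ have the same absolute integral closure and the same test algebras $B$. By adjunction,
\[
\Hom_{\wh{S_Q}}\big(B,\omega_{\wh{S_Q}}\big)=\Hom_{\wh{R_\q}}\big(B,\omega_{\wh{R_\q}}\big).
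\]
Taking $B$ large gives
\[
\tau(\wh{R_\q},\Delta)=\Tr\big(f^{1/N}\,\tau(\omega_{\wh{S_Q}})\big)\qquad\text{for every $Q$ over }\q .
\]
Since $S\otimes_R\wh{R_\q}=\prod_Q\wh{S_Q}$, the coherent subsheaf $\Tr\big(f^{1/N}\tau(\omega_{\mathfrak Y})\big)$ of $\omega_\fX$ has completed stalk $\tau(\wh{R_\q},\Delta)$ at every $\q\in X_p$. In particular it is an ideal of $\cO_\fX$. The BCM-regular locus is the complement of its zero set, and so is open in $X_p$.

Finally, the BCM-rational locus is the intersection of the Cohen--Macaulay locus with the complement of the support of $\omega_\fX/\tau(\omega_\fX)$. The former is open because $X$ is excellent, and the latter is open by Theorem~\ref{thmA}.
\end{proof}

\end{document}
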